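\documentclass[10pt]{amsart}

\usepackage{amssymb}

\newcommand{\fr}[2]{\ensuremath{{#1}\langle{#2}\rangle}}
\newcommand{\ff}[2]{\ensuremath{{#1}(\langle{#2}\rangle)}}
\newcommand{\ps}[2]{\ensuremath{{#1}\langle\!\langle{#2}\rangle\!\rangle}}
\newcommand{\eps}{\varepsilon}

\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\op}{op}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Nonamenable skew fields without free subalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
It is shown that over every countable commutative field there is a two-generator skew field which is not amenable and contains no free algebra of rank two, hence no free field. Thus the analogue for skew fields of von Neumann's problem has a negative solution, and Makar-Limanov's conjecture on free subalgebras fails in every characteristic. The examples are optimal: $m$ elements freely generate a free field precisely when they expand all finite-dimensional subspaces by a factor of $m$, and every smaller factor is achieved in a skew field without free subalgebras.
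\end{abstract}

\maketitle

\section*{Introduction}

Two conjectures have guided the search for free objects in skew fields. One is Lichtman's \cite{aL77}, on free subgroups. The other, due to Makar-Limanov \cite{lM84}, predicts a free algebra of rank two in every skew field which is finitely generated and infinite-dimensional over its centre. It has been confirmed in many cases; see, for instance, \cite{lM83,BR12,BG16,jS11}. A recent preprint \cite{oA26} gives a negative answer to the Kurosh problem for division rings of characteristic zero, and so refutes Makar-Limanov's conjecture in that characteristic.

Free fields are harder to find. Chiba \cite{kC03} located them in complete valued skew fields. Ferreira, Fornaroli and S\'anchez \cite{FFS11} did so in Malcev-Neumann series rings, and recorded Lichtman's proof that there are none in the Weyl field or in fields of fractions of polycyclic group algebras. A general obstruction was found by Elek \cite{gE06,gE17}: free fields are not amenable, and neither is any skew field containing one. This is how Malcev-Neumann series rings are shown to be nonamenable in \cite{FFS11}. One is led to ask whether amenability is the only obstruction, that is, whether every nonamenable skew field contains a free field, or at least a free algebra. For groups, this is von Neumann's problem, settled in the negative by Ol'shanskii \cite{aO80}.

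In this paper we answer the question for skew fields. Given a countable commutative field $k$ of any characteristic, an integer $m\geq 2$ and $\eps>0$, we construct a skew field $D$, generated over $k$ by $x_1,\dots,x_m$, which contains no free algebra of rank two and in which
$$
\dim_k(W+x_1W+\dots+x_mW)\geq(m-\eps)\dim_kW
$$
for every finite-dimensional subspace $W$ (Theorem~\ref{th:main}). As far as we know, these are the first skew fields shown to be nonamenable without containing a free field, and the first counterexamples to Makar-Limanov's conjecture in positive characteristic. No result of \cite{oA26} is used. The case of an uncountable ground field remains open.

In Section~\ref{sec:free} we show that the inequality above with $\eps=0$ characterizes the free field, so the constant cannot be improved.

The skew field $D$ is obtained from a direct limit of power series rings over centrally finite division algebras. Section~\ref{sec:exp} bounds the expansion in such a ring in terms of its number of variables. Section~\ref{sec:rel} shows that a relation can be imposed on any two elements at the price of an arbitrarily small proportion of the variables. This plan is modelled on the torsion groups of positive rank gradient of Osin \cite{dO11} and Schlage-Puchta \cite{SP12}, while the successive specializations are in the spirit of \cite{kC03}. The last section assembles the limit.

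\section{Definitions and notation}

Throughout, $k$ is a commutative field, and all rings are $k$-algebras with identity. Free algebras and free fields sought inside a skew field are understood to have rank at least two.

Let $X=\{X_1,\dots,X_m\}$. An $n\times n$ matrix over the free algebra $\fr{k}{X}$ is \emph{full} if it is not the product of an $n\times(n-1)$ matrix and an $(n-1)\times n$ matrix. The \emph{free field} $\ff{k}{X}$ is obtained by universally inverting the full matrices. So elements $x_1,\dots,x_m$ of a skew field freely generate a free field if and only if $L(x)$ is invertible for all full $L$. By Higman's linearization, it is enough to test \emph{linear} matrices, whose entries have degree at most one. If a linear $n\times n$ matrix $L$ is not full, then there are invertible matrices $P,Q$ over $k$ such that $PLQ$ has an $a\times b$ block of zeros with $a+b>n$. We refer to \cite{pC95} for these facts, the last being \cite[Corollary~6.3.6]{pC95}.

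Given elements $x_1,\dots,x_m$ of an algebra $A$, we write $V=k+kx_1+\dots+kx_m$. We say that $x=(x_1,\dots,x_m)$ is \emph{$\lambda$-expanding} in $A$ if $\dim_kVW\geq\lambda\dim_kW$ for all finite-dimensional $k$-subspaces $W$ of $A$. The algebra $A$ is \emph{nonamenable} over $k$, in the sense of \cite{gE06}, exactly when some tuple is $\lambda$-expanding for some $\lambda>1$.

A positive integer will be called \emph{admissible} if it is invertible in $k$. Let $C$ be a division algebra with centre $Z$ and admissible degree $d$, so that $\dim_ZC=d^2$. Its reduced trace is denoted by $\Trd$. The degree over $Z$ of a commutative subfield of $C$ containing $Z$ divides $d$. Hence every $Z$-subalgebra $S$ of $C$ is a separable division algebra, and every $Z$-derivation $S\rightarrow C$ is inner. The \emph{degree} of an element or of a matrix is the degree of its minimal polynomial.

By a \emph{series ring} we mean a ring
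$$
B=\ps{C}{z_1,\dots,z_e}=C\otimes_Z\ps{Z}{z_1,\dots,z_e}
$$
of power series in noncommuting variables which commute with $C$, where $C$ is as above and $Z$ is infinite. The letters $C,Z,d,e$ will always refer to the series ring under discussion. The constant term of $u\in B$ is denoted by $\bar u$, and $u$ is a unit if and only if $\bar u\neq0$. If $\sum_ju_jz_j$ is the linear part of $u$, we write $u'\colon Z^e\rightarrow C$ for the map $v\mapsto\sum_ju_jv_j$.

\section{Free fields and expansion}\label{sec:free}

We begin by showing that free generators of a free field are recognized by their expansion. The equivalence of (1) and (2) below is close to the criterion of Mai, Speicher and Yin \cite[Theorem~1.1]{MSY19} for operators in a finite von Neumann algebra, and it rests on the same facts about linear matrices.

\begin{theorem}\label{th:free}
  Let $x_1,\dots,x_m$, with $m\geq2$, be elements of a skew field $D$. The following are equivalent.
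  \begin{enumerate}
  \item The elements $x_1,\dots,x_m$ freely generate a free field over $k$.
  \item $\dim VW>m\dim W$ for all nonzero finite-dimensional subspaces $W$ of $D$.
  \item The tuple $x$ is $m$-expanding in $D$.
  \end{enumerate}
\end{theorem}

\begin{proof}
  Let $w$ be a column whose $s$ entries form a basis of $W$. A \emph{relation} of $W$ is a linear row $r$ over $\fr{k}{X}$ with $r(x)w=0$. The relations form a $k$-space of dimension $(m+1)s-\dim VW$. So (2) says that this dimension is less than $s$ whenever $s>0$.

  Assume (1), and let $W$ be a counterexample to (2) of least dimension $s$. Then $s$ independent relations form a square matrix $L$ with $L(x)w=0$, which cannot be full. After changes of bases, $L$ has an $a\times b$ block of zeros with $a+b>s$. This gives $a$ independent relations on only $s-b$ basis vectors, where $0<s-b<a\leq s$, against minimality.

  Assume (2), and let $L$ be a square linear matrix with $L(x)w=0$ for some $w\neq0$. After a change of basis over $k$, the first $s$ entries of $w$ are linearly independent and the others are zero. The rows of the submatrix formed by the first $s$ columns of $L$ are relations, so they span a $k$-space of dimension less than $s$. Hence $L$ is not full, and (1) follows.

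  It remains to show that (3) implies (2). By (3), $\varphi(W)=\dim VW-m\dim W$ is nonnegative. Call $W$ \emph{tight} if $\varphi(W)=0$. Right translates of tight subspaces are tight. So are intersections, since
  $$
  \varphi(W+W')+\varphi(W\cap W')\leq\varphi(W)+\varphi(W').
  $$
  Suppose that there is a nonzero tight subspace, and take one, $H$, of least dimension, with $1\in H$. If $W$ is tight and $0\neq w\in W$, then $W\cap Hw$ is tight and nonzero, so $Hw\subseteq W$. Thus $H$ is a skew field, and tight subspaces are left $H$-spaces. As $m\geq2$, there is $a\in VH\setminus H$. Then $V(H+ka)=VH+\sum_ikx_ia$, so $H+ka$ is tight. Therefore $\dim H$ divides $\dim H+1$. This means that $H=k$ and $\dim V=m$. But now $a\in V\cap Va$ gives $\dim V(k+ka)\leq2m-1$, contradicting (3).
\end{proof}

\section{Expansion in series rings}\label{sec:exp}

In this section we introduce two operations on series rings and a number, the defect, which controls expansion and is easily followed through both of them.

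Let $B$ be a series ring. Let $\Delta$ be a central simple algebra of degree $n$ over a commutative field $Z_*\supseteq Z$. Let $\Omega$ be a ring of commutative power series over $Z_*$ in finitely many variables, with maximal ideal $\mathfrak m$ and field of fractions $K$. A \emph{point of order $n$} is an $e$-tuple $Q$ of elements of $\Delta\otimes_{Z_*}\mathfrak m$. Put $\Delta_K=\Delta\otimes_{Z_*}K$. Substitution gives a homomorphism
$$
B\longrightarrow C\otimes_Z\Delta_K,\qquad u\longmapsto u(Q).
$$
We write $\partial_vu(Q)$ for the derivative of $u$ at $Q$ in the direction $v\in\Delta_K^e$; it is $K$-linear in $v$. The point is \emph{generic} if its $en^2$ coordinates in a basis of $\Delta$ are the variables $\xi$ of $\Omega$.

Every point comes from a generic one by a continuous substitution. Two generic points of the same order differ, over a common splitting field, by a linear change of variables. Thus the rank of a linear map built from values and derivatives of given elements of $B$ is the same at all generic points of order $n$, and it is no larger at any other point of order $n$. We shall use this repeatedly.

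\begin{lemma}\label{le:indep}
  Let $u_1,\dots,u_s\in B$ be linearly independent over $Z$. For all large $n$, their values are linearly independent over $K$ at some point consisting of upper triangular $n\times n$ matrices over $Z[[\xi]]$, and hence at generic points of order $n$.
\end{lemma}

\begin{proof}
  Choose $q$ such that the $u_i$ are independent modulo $(z)^q$. In a suitable basis, the left multiplications by $z_1,\dots,z_e$ on $\fr{Z}{z}/(z)^q$ form a tuple $Y$ of strictly upper triangular matrices, which we enlarge to size $n$ with zeros. The $u_i(\xi Y)$ are polynomials in one variable $\xi$, and they are independent at $\xi=1$.
\end{proof}

For admissible $n$, let $\sigma$ permute indeterminates $t_1,\dots,t_n$ cyclically, and let $\Delta_n$ be the field of fractions of the skew polynomial ring $Z(t_1,\dots,t_n)[y;\sigma]$. It is a division algebra of degree $n$ over its centre $Z_{(n)}$. The algebra $C\otimes_Z\Delta_n$ is a central localization of the domain $C(t_1,\dots,t_n)[y;\sigma]$. So it is a division algebra of degree $dn$ over $Z_{(n)}$.

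A \emph{base point} of order $n$ is a point $b\in(\tau\Delta_n[[\tau]])^e$. Fix a basis $\{\delta_\alpha\}$ of $\Delta_n$. Any nonzero $\Theta\in Z_{(n)}[[\xi]]$ is nonzero at the coordinates of some base point: multiply by $\tau$ a vector at which the lowest form of $\Theta$ does not vanish. In particular, any finitely many generic ranks are attained simultaneously at a base point. The \emph{inflation} of $B$ at $b$ is the homomorphism of $C$-rings
$$
B\longrightarrow\ps{C^*}{z_{j\alpha}},\qquad
z_j\longmapsto b_j+\sum_\alpha\delta_\alpha z_{j\alpha},\qquad
\text{where } C^*=(C\otimes_Z\Delta_n)((\tau)).
$$
The substitution converges in $\ps{(C\otimes_Z\Delta_n)[[\tau]]}{z_{j\alpha}}$. The target is a series ring in $en^2$ variables, and $C^*$ has degree $dn$ over $Z^*=Z_{(n)}((\tau))$. The image of $u$ has constant term $u(b)$, and its linear part is the map $v\mapsto\partial_vu(b)$ on $\Delta_n((\tau))^e$. By Lemma~\ref{le:indep}, every nonzero element of $B$ becomes a unit in some inflation.

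Now let $t_1,\dots,t_\ell\in\ps{Z}{z}$ be series with zero constant terms and linearly independent linear parts. By the formal inverse function theorem they are part of a system of variables. Setting them equal to zero maps $B$ onto a series ring over $C$ in $e-\ell$ variables. We call this map a \emph{restriction of codimension $\ell$}. Elements will keep their names under inflations and restrictions.

We say that $x\in B^m$ has \emph{defect} $\eps$ if
$$
x'=(x_1',\dots,x_m')\colon Z^e\rightarrow C^m\ \text{ is injective}\qquad\text{and}\qquad e=(m-\eps)d^2.
$$

\begin{lemma}\label{le:defect}
  Suppose that $x$ has defect $\eps$. Then it has defect $\eps$ after an inflation, and defect $\eps+\ell/d^2$ after a restriction of codimension $\ell$.
\end{lemma}

\begin{proof}
  An inflation does not change $e/d^2$. The new linear part is defined over $Z_{(n)}[[\tau]]$, and modulo $\tau$ it is the injective map $x'\otimes1_{\Delta_n}$. A restriction restricts $x'$ to a subspace of codimension $\ell$.
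\end{proof}

Two lemmas of linear algebra will be needed. The second adapts the argument of \cite[Proposition~3.1]{gE06}.

\begin{lemma}\label{le:avoid}
  Let $P$ be a finite-dimensional division algebra over an infinite commutative field $Z$, and let $M$ be a finite-dimensional left $P$-space. Let $0\neq W\subseteq P$ and $U\subseteq M$ be $Z$-subspaces with $\dim_ZW+\dim_ZU\leq\dim_ZM$. Then there is $v\in M$ such that $wv\notin U$ for all nonzero $w\in W$.
\end{lemma}

\begin{proof}
  The rational map $(w,u)\mapsto w^{-1}u$ from $W\times U$ to $M$ is constant on lines through the origin. So its image lies in a proper subvariety of $M$. Since $Z$ is infinite, some $v\in M$ lies outside that subvariety.
\end{proof}

\begin{lemma}\label{le:descent}
  Let $x\in B^m$. If $\dim_ZVW\geq\lambda\dim_ZW$ for all finite-dimensional $Z$-subspaces $W$ of $B$, then $x$ is $\lambda$-expanding in $B$.
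\end{lemma}

\begin{proof}
  Otherwise, take a nonzero $k$-subspace $W$ of least dimension for which the ratio $\mu=\dim_kVW/\dim_kW$ is less than $\lambda$. Then $\dim_kVU\geq\mu\dim_kU$ for all subspaces $U$ of $W$.

  We claim that $\dim_ZVU\geq\mu\dim_ZU$ for all $Z$-subspaces $U$ of $W\otimes_kZ$, where $VU$ is formed in $VW\otimes_kZ$. A counterexample is a solution of finitely many polynomial equations and inequations over $k$. By the Nullstellensatz, there would be one over a finite extension of $k$, of degree $s$ say. Regard it as a $k$-subspace $U$ of $W^s$. Let $U_i$ consist of the $i$th coordinates of those vectors in $U$ whose earlier coordinates vanish, and define $(VU)_i$ likewise. Since $VU_i\subseteq(VU)_i$, we get
  $$
  \dim_kVU\geq\sum_i\dim_kVU_i\geq\mu\sum_i\dim_kU_i=\mu\dim_kU,
  $$
  which proves the claim.

  Apply it to the kernel $U$ of $W\otimes_kZ\rightarrow ZW$. As $VU$ lies in the kernel of $VW\otimes_kZ\rightarrow VZW$, we obtain
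  $$
  \dim_ZVZW\leq\mu(\dim_kW-\dim_ZU)=\mu\dim_ZZW,
  $$
  against the hypothesis.
\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{th:expansion}
  If $x\in B^m$ has defect $\eps$, then $x$ is $(m-\eps)$-expanding in $B$.
\end{theorem}

\begin{proof}
  By Lemma~\ref{le:descent}, it suffices to consider a $Z$-subspace $W$ of dimension $s>0$, and to take all dimensions over $Z$. Let
  $$
  R=\Big\{(w_1,\dots,w_m)\in W^m : \sum_ix_iw_i\in W\Big\},\qquad r=\dim R.
  $$
  Then $\dim VW=(m+1)s-r$, so we must show that $r\leq(1+\eps)s$.

  By Lemma~\ref{le:indep}, there are inflations of arbitrarily large order in which the constant terms of a basis of $W$ are linearly independent over the new centre. Passing to one of them, and to the span of the image of $W$, preserves $s$ and $\eps$ and does not decrease $r$. So we may assume that $w\mapsto\bar w$ is injective on $W$, and it will be enough to prove that
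  \begin{equation}\label{eq:bound}
    r\leq s+\eps N/q,\qquad\text{where } N=d^2\text{ and } q=\lfloor N/s\rfloor,
  \end{equation}
  because $N/q\rightarrow s$ as $N\rightarrow\infty$.

  Let $E=\End_Z(C)\cong C\otimes_ZC^{\op}$. For $y\in C^e$ and $u\in B$ with linear part $\sum_ju_jz_j$, define $\delta_y(u)\in E$ by $\delta_y(u)(c)=\sum_ju_jcy_j$. Then
  \begin{equation}\label{eq:leibniz}
    \delta_y(uw)(c)=\delta_y(u)(\bar wc)+\bar u\,\delta_y(w)(c).
  \end{equation}
  The map $y\mapsto(\delta_y(x_1),\dots,\delta_y(x_m))$ is $x'\otimes1_{C^{\op}}$, which is injective. So its image $T$ has codimension $mN^2-eN=\eps N^2$ in $E^m=\Hom_Z(C^m,C)$.

  By repeated use of Lemma~\ref{le:avoid}, choose nonzero $v_1,\dots,v_q\in C$ such that the sum $\overline Wv_1+\dots+\overline Wv_q$ is direct. Then $R'=\overline Rv_1\oplus\dots\oplus\overline Rv_q$ is a subspace of $C^m$ of dimension $qr$. Restriction of maps is a surjection $\Psi\colon E^m\rightarrow\Hom_Z(R',C)$, whence
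  $$
  \dim\Psi(T)\geq qrN-\eps N^2.
  $$
  On the other hand, if $(w_1,\dots,w_m)\in R$ and $w_0=\sum_ix_iw_i\in W$, then \eqref{eq:leibniz} gives
  $$
  \sum_i\delta_y(x_i)(\bar w_iv_h)=\delta_y(w_0)(v_h)-\sum_i\bar x_i\,\delta_y(w_i)(v_h).
  $$
  So the element of $\Psi(T)$ defined by $y$ is a linear function of the $q$ maps $W\rightarrow C$, $w\mapsto\delta_y(w)(v_h)$. Hence $\dim\Psi(T)\leq qsN$, and \eqref{eq:bound} follows.
\end{proof}

\section{Imposing relations in series rings}\label{sec:rel}

Call $f,g\in B$ \emph{free} if they freely generate a free $Z$-algebra. Our aim is to destroy the freeness of a given pair while barely changing the defect. An equation in $B$ amounts to $d^2$ equations over $Z$, which is too many. We shall instead fix the eigenvalues of a suitable polynomial in $f$ and $g$, and there are at most $d$ of those.

Let $F$ be the $Z$-subalgebra of $B$ generated by $f$ and $g$. Let $S\subseteq C$ be its algebra of constant terms, and let $I$ be the kernel of $F\rightarrow S$. We say that the pair is \emph{nondegenerate} in $B$ if the linear forms $\Trd\circ\,u'$ on $Z^e$, for $u\in I$, span a space of dimension at least $d$.

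\begin{lemma}\label{le:nondeg}
  Let $f,g\in B$ be free. For infinitely many admissible $n$ there is a nonzero $\Theta\in Z_{(n)}[[\xi]]$ such that the pair is nondegenerate in the inflation at every base point $b$ of order $n$ with $\Theta(b)\neq0$.
\end{lemma}

\begin{proof}
  For a point $Q$ of order $n$, put $A=C\otimes_Z\Delta_K$ and define $\Phi_Q\colon\Delta_K^e\oplus A\rightarrow A^2$ by
  $$
  \Phi_Q(v,c)=\big(\partial_vf(Q)-[c,f(Q)],\ \partial_vg(Q)-[c,g(Q)]\big).
  $$
  Call $v$ \emph{trivial} if $\Phi_Q(v,c)=0$ for some $c$. In that case $\partial_vu(Q)=[c,u(Q)]$ for all $u\in F$. Let $\rho(Q)$ be the codimension of the space of trivial directions, and let $\gamma(Q)$ be the dimension of the centralizer of $\{f(Q),g(Q)\}$ in $A$. Then
  \begin{equation}\label{eq:rank}
    \rank\Phi_Q=d^2n^2+\rho(Q)-\gamma(Q).
  \end{equation}
  The first part of the proof constructs points with $\rho(Q)-\gamma(Q)\geq dn$.

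  As $F$ is infinite-dimensional, there is a nonzero $h\in I$. By Lemma~\ref{le:indep}, it is nonzero at the generic points of some admissible order $n_0$. Its value there is invertible over $K$, because $(C\otimes_Z\Delta_{n_0})[[\xi]]$ is a domain. Let $\chi(T;\xi)$ be the reduced characteristic polynomial of the value of $h$ at generic $n_0\times n_0$ matrices. Then $\chi(0;\xi)\neq0$ and $\chi(T;0)=T^{dn_0}$. So, for disjoint sets of variables $\xi$ and $\xi'$, the polynomials $\chi(T;\xi)$ and $\chi(T;\xi')$ are coprime: their resultant is nonzero at $\xi'=0$.

  Since $F$ satisfies no polynomial identity, some nonzero $u\in F$ vanishes at generic $n_0\times n_0$ matrices. Let $U_j$ be the point consisting of block upper triangular matrices with $j$ diagonal blocks of size $n_0$, all permitted entries being independent variables. By Lemma~\ref{le:indep}, there is $j\geq1$ with $u(U_j)=0$ and $u(U_{j+1})\neq0$. Write $U_{j+1}=(M\oplus N)+v$, where $M$ and $N$ are copies of $U_j$ and $U_1$, and $v$ is the off-diagonal part. Then $u(M\oplus N)=0$, while $\partial_vu(M\oplus N)=u(U_{j+1})\neq0$. So $v$ is not trivial at $M\oplus N$.

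  Now take copies of $M$ and $N$ in disjoint sets of variables, and let
  $$
  Q=M_1\oplus\dots\oplus M_s\oplus N_1\oplus\dots\oplus N_{s'},
  $$
  with $s'\in\{s,s+1\}$ chosen so that the order $n=n_0(sj+s')$ is admissible. The map $\Phi_Q$ respects the decomposition into blocks indexed by pairs of summands, and each block $(M_a,N_b)$ contains a nontrivial direction. Hence $\rho(Q)\geq s^2$. The point $Q$ is block triangular with independent generic diagonal blocks of size $n_0$. So, over an algebraic closure of $K$, $h(Q)$ is a $dn\times dn$ matrix whose eigenvalues have multiplicity at most $dn_0$. Therefore $\gamma(Q)\leq d^2n_0n$. As $n$ grows linearly with $s$, we get $\rho(Q)-\gamma(Q)\geq dn$ for all large $s$.

  Fix such an $n$. Let $\Theta$ be a product of two nonzero minors, chosen so that $\Theta(b)\neq0$ forces both $\rank\Phi_b$ and the dimension of the span of the monomials in $f(b),g(b)$ to take their generic values. For such $b$, \eqref{eq:rank} gives $\rho(b)\geq dn$. Let $S^*$ and $I^*$ be the analogues of $S$ and $I$ in the inflation at $b$. To finish, we show that a direction $v$ is trivial if $\Trd(u'(v))=0$ for all $u\in I^*$. After scaling, $v\in\Delta_n[[\tau]]^e$.

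  Let $\nu_1,\dots,\nu_r$ be monomials in $f,g$ whose constant terms form a basis of $S^*$. By the choice of $\Theta$, the exterior product of any $r+1$ monomials vanishes at the generic point. Hence it vanishes at $b+\iota v$, where $\iota$ is central and $\iota^2=0$. For $u\in I^*$ this gives
  $$
  \bar\nu_1\wedge\dots\wedge\bar\nu_r\wedge\iota\,u'(v)=0,
  $$
  so that $u'(v)\in S^*$. Thus $\{u'(v):u\in I^*\}$ is a left ideal of the division algebra $S^*$. The reduced trace vanishes on it, and $\Trd(1)=dn\neq0$, so this ideal is zero. Therefore $u\mapsto u'(v)$ induces a derivation $S^*\rightarrow C^*$. This derivation is inner, which says that $v$ is trivial.
\end{proof}

The next lemma will take care of multiple eigenvalues.

\begin{lemma}\label{le:scalar}
  Work with matrices over an algebraically closed commutative field.
  \begin{enumerate}
  \item If $A\in M_\mu$ has nonzero trace, then $\max_{T\in M_n}\deg(A\otimes T)\geq n$, with equality only if $A$ is scalar.
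  \item If $P\in M_\mu\otimes M_n$ and $\deg(1\otimes T+P)\leq n$ for all $T\in M_n$, then $P\in1\otimes M_n$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (1) Take $T$ diagonal with entries $\sigma_1,\dots,\sigma_n$ in general position. A nonzero eigenvalue $\alpha$ of $A$ gives $n$ distinct eigenvalues $\alpha\sigma_i$ of $A\otimes T$. Another eigenvalue of $A$, or a nontrivial Jordan block, increases the degree.

  (2) The hypothesis persists over field extensions, so $1\otimes T+\tau P$ has degree at most $n$ for an indeterminate $\tau$. Take $T$ diagonal with distinct entries $\sigma_i$, and let $p_0$ be its minimal polynomial. The minimal polynomial of $1\otimes T+\tau P$ must then have the form $p_0+\tau p_1+\dotsb$. Substitute the matrix into it, and look at the coefficient of $\tau$ in the $i$th diagonal $\mu\times\mu$ block. This gives $p_0'(\sigma_i)P_{ii}+p_1(\sigma_i)=0$, so $P_{ii}$ is scalar. The same holds in every basis of the second factor. In other words, $(1\otimes\tr)(P(1\otimes E))$ is scalar for every idempotent $E$ of rank one. These idempotents span $M_n$, so $P\in1\otimes M_n$.
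\end{proof}

\begin{theorem}\label{th:relation}
  Let $f,g\in B$, let $x\in B^m$ have defect $\eps$, and let $\eta>0$. There is a composite of inflations and at most one restriction after which $f,g$ are not free and $x$ has defect less than $\eps+\eta$.
\end{theorem}

\begin{proof}
  After a first inflation, $d>1/\eta$. We may assume that $f,g$ remain free in all iterated inflations of this ring, since otherwise there is nothing to prove. In each of them, let $\ell$ be the greatest degree over $Z$ of an element of $S$. Then $\mu=d/\ell$ is a positive integer. By Lemma~\ref{le:nondeg}, the pair is nondegenerate in some iterated inflation. Among those choose one with $\mu$ least, and call it $B$.

  Let $n$ be one of the integers which Lemma~\ref{le:nondeg} provides for this $B$. Then
  \begin{equation}\label{eq:degree}
    \deg w(Q)\leq\ell n\quad\text{for all $w\in F$ and all points $Q$ of order $n$}.
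  \end{equation}
  Indeed, a failure of \eqref{eq:degree} would occur at the generic point, and hence at a base point $b$ with $\Theta(b)\neq0$. The inflation at $b$ would contradict the minimality of $\mu$.

  Choose $\theta\in S$ of degree $\ell$, with minimal polynomial $\pi$. The set $\{u':u\in I\}$ is a left $Z(\theta)$-space. By nondegeneracy, its elements with $\Trd\circ\,u'=0$ form a $Z$-subspace of codimension at least $d\geq\ell$. By Lemma~\ref{le:avoid}, there is $u\in I$ such that the forms $\Trd(\theta^iu')$, for $0\leq i<\ell$, are linearly independent. Take $w_0\in F$ with $\bar w_0=\theta$. For all but finitely many $c\in Z$, the element $w=w_0+cu$ has constant term $\theta$ and linearly independent forms $\Trd(\theta^iw')$. Fix such a $w$. As $w\notin Z$, $\pi(w)$ is a nonzero element of the free algebra $F$. We shall find a restriction of codimension $\ell$ in which $\pi(w)=0$. This will prove the theorem, by Lemma~\ref{le:defect}, since $\ell/d^2\leq1/d<\eta$.

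  Let $H$ be the centralizer of $\theta$ in $C$. Since $\theta$ is separable, $C=H\oplus[\theta,C]$. Conjugation by $1+a$, with $a$ homogeneous of positive degree, changes $w$ by $[a,\theta]$ and terms of higher degree. Proceeding degree by degree, we see that $w$ is conjugate in $B$ to $\theta+N$, where $N\in\ps{H}{z}$ has zero constant term and $\Trd(\theta^iN')=\Trd(\theta^iw')$. So the series
  $$
  t_i=\Trd(\theta^iN)\in\ps{Z}{z},\qquad 0\leq i<\ell,
  $$
  with traces taken coefficientwise, define a restriction of codimension $\ell$. It remains to show that $N$ vanishes in it.

  This can be checked over an algebraic closure $\bar Z$ of $Z$. There $H$ becomes $M_\mu(\bar Z)^\ell$, the element $\theta$ becomes a tuple of distinct scalars $\theta_1,\dots,\theta_\ell$, and $N=(N_1,\dots,N_\ell)$. The series $s_\alpha=\tr N_\alpha$ span the same space as the $t_i=\sum_\alpha\theta_\alpha^is_\alpha$. Complete them to a system of variables $s_1,\dots,s_\ell,y_1,\dots,y_{e-\ell}$.

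  Suppose that $N|_{s=0}$ is nonzero, and let $q\geq1$ be its order. Give each $s_\alpha$ weight $q$ and each $y_j$ weight $1$. Then $N_\alpha$ has no terms of weight less than $q$, and its part of weight $q$ is
  $$
  G_\alpha(s,y)=\sum_\beta A_{\alpha\beta}s_\beta+P_\alpha(y),\qquad
  \tr A_{\alpha\alpha}=1,\quad \tr P_\alpha=0.
  $$
  Here $A_{\alpha\beta}\in M_\mu(\bar Z)$, and the $P_\alpha$ are homogeneous of degree $q$ and not all zero.

  Take a large $n$ for which \eqref{eq:degree} holds. For any tuples $T,Y$ of $n\times n$ matrices over $\bar Z$, the substitution $s=\tau^qT$, $y=\tau Y$ defines a point $Q$ over $\bar Z[[\tau]]$. The value $w(Q)$ is conjugate to the direct sum of the matrices
  $$
  \theta_\alpha+\tau^q\big(G_\alpha(T,Y)+O(\tau)\big),\qquad1\leq\alpha\leq\ell.
  $$
  Their minimal polynomials are pairwise coprime, and the $\alpha$th has degree at least $\deg G_\alpha(T,Y)$. So $\sum_\alpha\deg G_\alpha(T,Y)\leq\ell n$. Each summand attains its maximum on a dense open set, and therefore
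  $$
  \sum_{\alpha=1}^{\ell}\max_{T,Y}\deg G_\alpha(T,Y)\leq\ell n.
  $$
  Setting $Y=0$ and $T_\beta=0$ for $\beta\neq\alpha$, we see from Lemma~\ref{le:scalar}(1) that each maximum is at least $n$. So each equals $n$, and each $A_{\alpha\alpha}$ is a nonzero scalar. Now let $Y$ be arbitrary, keeping $T_\beta=0$ for $\beta\neq\alpha$. By Lemma~\ref{le:scalar}(2), $P_\alpha(Y)\in1\otimes M_n$. Since $\tr P_\alpha=0$ and $\mu$ is admissible, $P_\alpha(Y)=0$. But a nonzero polynomial does not vanish on all $n\times n$ matrices when $n$ is large. Hence all $P_\alpha$ are zero, a contradiction.
\end{proof}

\section{Nonamenable skew fields that do not contain free algebras}\label{sec:main}

The relations given by Theorem~\ref{th:relation} have coefficients in a large central field. The following form of \cite[Lemma~1]{MM91} shows that this is harmless.

\begin{lemma}\label{le:scalars}
  Let $A$ be a nonzero algebra over a commutative field $Z$ with prime field $k_0$. If $f,g\in A$ freely generate a free $k_0$-algebra, then they freely generate a free $Z$-algebra.
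\end{lemma}

\begin{proof}
  If not, take a relation $\sum_{i=1}^rc_iu_i=0$, with $c_i\in Z^\times$ and $u_i\in\fr{k_0}{f,g}$ linearly independent over $k_0$, in which $r\geq1$ is least. Clearly $r\geq2$. Let $v=f^ng^n$, where $n$ exceeds the degrees of the polynomials $u_i$. Then $\sum_{i\geq2}c_i(u_ivu_1-u_1vu_i)=0$. The map $a\otimes b\mapsto avb$ is injective on the tensor square of the space of polynomials over $k_0$ of degree less than $n$. So the elements $u_ivu_1-u_1vu_i$, for $i\geq2$, are linearly independent over $k_0$, and we have a shorter relation.
\end{proof}

We are ready to prove the main theorem.

\begin{theorem}\label{th:main}
  Let $k$ be a finite or countably infinite commutative field, let $m\geq2$ and let $0<\eps<1$. There exists a skew field $D$, with $k$ in its centre and generated as a skew field over $k$ by elements $x_1,\dots,x_m$, such that
  \begin{enumerate}
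  \item $\dim_k(W+x_1W+\dots+x_mW)\geq(m-\eps)\dim_kW$ for every finite-dimensional $k$-subspace $W$ of $D$;
  \item $D$ contains no free algebra of rank two over any central subfield.
  \end{enumerate}
  In particular, $D$ is nonamenable over $k$ and contains no free field.
\end{theorem}

\begin{proof}
  Let $B_0=\ps{k(t)}{z_1,\dots,z_m}$ and $x=(z_1,\dots,z_m)$, a tuple of defect $0$. We construct series rings $B_0\rightarrow B_1\rightarrow\dotsb$, each map being a composite of inflations and restrictions. Let $A_i$ be the smallest $k$-subalgebra of $B_i$ which contains $x_1,\dots,x_m$ and the inverse of each of its elements that is a unit of $B_i$. Then $A_i$ is countable, and it is mapped into $A_{i+1}$.

  At step $i$ we treat one pair $(f,g)\in A_i^2$. If $f\neq0$, we first make it a unit by an inflation. Then we apply Theorem~\ref{th:relation} to $f,g$, with $\eta=2^{-i-1}\eps$, to obtain $B_{i+1}$. By a diagonal enumeration we arrange that, for every $j$, the image of every pair in $A_j^2$ is treated at some step $i\geq j$. The defect of $x$ is less than $\eps$ in every $B_i$.

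  Let $D=\varinjlim A_i\subseteq B_\infty=\varinjlim B_i$. Then $D$ is a nonzero ring in which every nonzero element is invertible, that is, a skew field. By the definition of the $A_i$, it is generated by $x_1,\dots,x_m$.

  Let $W$ be a subspace of $D$ with basis $w_1,\dots,w_s$, and lift this basis to some $A_i$. For large $i$, all $k$-linear relations among the elements $w_h$ and $x_jw_h$ which hold in $D$ already hold in $A_i$. So (1) follows from Theorem~\ref{th:expansion}.

  The centres of the coefficient algebras of the $B_i$ form a chain, whose union $Z_\infty$ is a central subfield of $B_\infty$. By construction, no two elements of $D$ freely generate a free $Z_\infty$-algebra. By Lemma~\ref{le:scalars}, no two of them freely generate a free algebra over the prime field. This implies (2).
\end{proof}

By Theorem~\ref{th:free}, the statement is false for $\eps=0$. Thus $m$ is the exact threshold: an $m$-expanding $m$-tuple generates a free field, while no smaller constant forces even a free subalgebra.

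\begin{corollary}\label{cor:ML}
  In every characteristic there is a two-generator skew field which is infinite-dimensional over its centre and contains no free algebra of rank two. In particular, it contains no group algebra of a noncyclic free group.
\end{corollary}

\begin{proof}
  Apply Theorem~\ref{th:main} to the prime field, with $m=2$. A skew field which is finite-dimensional over its centre is amenable, by \cite[Theorem~1(a)]{gE06}.
\end{proof}

A group algebra which is a domain satisfies the Ore condition only if the group is amenable \cite{BK19}. The next corollary shows how far this is from extending to other domains.

\begin{corollary}
  For $k$, $m$ and $\eps$ as in Theorem~\ref{th:main}, there is a nonamenable domain, generated as a $k$-algebra by $m$ elements and with exponential growth rate at least $m-\eps$, all of whose subalgebras are left and right Ore domains.
\end{corollary}

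\begin{proof}
  Take the subalgebra of $D$ generated by $x_1,\dots,x_m$. By Theorem~\ref{th:main}(1), it is nonamenable and $\dim V^n\geq(m-\eps)^n$. A domain which fails one of the Ore conditions contains a free algebra of rank two, by \cite[Proposition~10.25]{tL99}.
\end{proof}

Since $D$ is infinite-dimensional over its centre, the Laurent series field $D((z))$ does contain a free field, by \cite[Corollary~2.3]{FFS11}. Theorem~\ref{th:main} shows that in results of that kind completeness cannot be replaced by nonamenability. Countability of $k$ was used only to enumerate the pairs of elements of $D$, but our method gives no way around it. We do not know whether a nonamenable skew field with uncountable centre must contain a free field.

\begin{thebibliography}{99}

\bibitem{BK19}
  \textsc{L. Bartholdi},
  Amenability of groups is characterized by Myhill's theorem (with an appendix by D.~Kielak),
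  \textit{J. Eur. Math. Soc.}~\textbf{21} (2019), 3191--3197.

\bibitem{BG16}
  \textsc{J. P. Bell and J. Z. Gon\c calves},
  Free algebras and free groups in Ore extensions and free group algebras in division rings,
  \textit{J. Algebra}~\textbf{455} (2016), 235--250.

\bibitem{BR12}
  \textsc{J. P. Bell and D. Rogalski},
  Free subalgebras of quotient rings of Ore extensions,
  \textit{Algebra Number Theory}~\textbf{6} (2012), 1349--1367.

\bibitem{kC03}
  \textsc{K. Chiba},
  Free fields in complete skew fields and their valuations,
  \textit{J. Algebra}~\textbf{263} (2003), 75--87.

\bibitem{pC95}
  \textsc{P. M. Cohn},
  \textit{Skew Fields. Theory of General Division Rings},
  Cambridge University Press, Cambridge, 1995.

\bibitem{gE06}
  \textsc{G. Elek},
  The amenability and non-amenability of skew fields,
  \textit{Proc. Amer. Math. Soc.}~\textbf{134} (2006), 637--644.

\bibitem{gE17}
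  \textsc{G. Elek},
  Infinite dimensional representations of finite dimensional algebras and amenability,
  arXiv:1512.03959.

\bibitem{FFS11}
  \textsc{V. O. Ferreira, \'E. Z. Fornaroli and J. S\'anchez},
  Free fields in Malcev-Neumann series rings,
  arXiv:1108.3311.

\bibitem{tL99}
  \textsc{T. Y. Lam},
  \textit{Lectures on Modules and Rings},
  Springer-Verlag, New York, 1999.

\bibitem{aL77}
  \textsc{A. I. Lichtman},
  On subgroups of the multiplicative group of skew fields,
  \textit{Proc. Amer. Math. Soc.}~\textbf{63} (1977), 15--16.

\bibitem{MSY19}
  \textsc{T. Mai, R. Speicher and S. Yin},
  The free field: realization via unbounded operators and Atiyah property,
  arXiv:1905.08187.

\bibitem{lM83}
  \textsc{L. Makar-Limanov},
  The skew field of fractions of the Weyl algebra contains a free noncommutative subalgebra,
  \textit{Comm. Algebra}~\textbf{11} (1983), 2003--2006.

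\bibitem{lM84}
  \textsc{L. Makar-Limanov},
  On free subobjects of skew fields,
  in \textit{Methods in Ring Theory (Antwerp, 1983)}, Reidel, Dordrecht, 1984, 281--285.

\bibitem{MM91}
  \textsc{L. Makar-Limanov and P. Malcolmson},
  Free subalgebras of enveloping fields,
  \textit{Proc. Amer. Math. Soc.}~\textbf{111} (1991), 315--322.

\bibitem{aO80}
  \textsc{A. Yu. Ol'shanskii},
  On the question of the existence of an invariant mean on a group,
  \textit{Uspekhi Mat. Nauk}~\textbf{35} (1980), 199--200.

\bibitem{oA26}
  \textsc{OpenAI},
  A counterexample to Kurosh's division-ring problem,
  preprint, 23 September 2026, github.com/openai/math.

\bibitem{dO11}
  \textsc{D. Osin},
  Rank gradient of torsion groups,
  \textit{Bull. Lond. Math. Soc.}~\textbf{43} (2011), 10--16.

\bibitem{jS11}
  \textsc{J. S\'anchez},
  Free group algebras in Malcev-Neumann skew fields of fractions,
  arXiv:1107.2429.

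\bibitem{SP12}
  \textsc{J.-C. Schlage-Puchta},
  A $p$-group with positive rank gradient,
  \textit{J. Group Theory}~\textbf{15} (2012), 261--270.

\end{thebibliography}
\end{document}
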